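# The linearized Peierls–Boltzmann equation from Hamiltonian lattice dynamics, for all kinetic times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the pinned quartic crystal and the discrete nonlinear Schrödinger equation in thermal equilibrium, in dimension $d\ge3$. We prove that in the weak coupling limit the time correlations of the Wigner function are governed by the linearized phonon Boltzmann equation, on every bounded interval of kinetic time. This proves the kinetic conjecture for the Green–Kubo current correlation of the crystal. We also remove the restrictions to short times and to $d\ge4$ from the Lukkarinen–Spohn theorem for nearest-neighbour coupling. No noise is added to the dynamics.

## 1. Results

Fix $d\ge3$ and $\beta,\mu>0$. Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, $\Lambda^*=(2\pi/L)\Lambda\subset\mathbb T^d$ and $\hat f(k)=L^{-d/2}\sum_xe^{-ikx}f_x$. The measure $dk$ has mass one. For $\lambda>0$ consider

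$$\text{(S)}\quad i\dot\psi=(\mu-\Delta)\psi+\lambda|\psi|^2\psi,\qquad H=\langle\psi,(\mu-\Delta)\psi\rangle+\tfrac\lambda2\sum|\psi_x|^4,$$

$$\text{(C)}\quad \ddot Q=-(\mu-\Delta)Q-\lambda Q^3,\qquad H=\tfrac12\|\dot Q\|^2+\tfrac12\langle Q,(\mu-\Delta)Q\rangle+\tfrac\lambda4\sum Q_x^4 .$$

The initial data have the invariant Gibbs law $Z^{-1}e^{-\beta H}$. The dispersion relation $\omega_\mu(k)$ is $\mu+2\sum_j(1-\cos k^j)$ for (S), and its square root for (C).

The renormalized mass is $\mu_\lambda=\mu+2\lambda\mathbb E|\psi_0|^2$ for (S), and $\mu_\lambda=\mu+3\lambda\mathbb EQ_0^2$ for (C). For (C), define the phonon field by
$$\sqrt2\,\hat\psi=\omega_{\mu_\lambda}^{1/2}\hat Q+i\omega_{\mu_\lambda}^{-1/2}\partial_t\hat Q.$$
The Fourier modes of the Wigner fluctuation field are
$$\mathcal N_p(f)=L^{-d/2}\sum_{k\in\Lambda^*}f(k)\Big(\hat\psi(k+p)\overline{\hat\psi(k)}-\mathbb E\,\hat\psi(k+p)\overline{\hat\psi(k)}\Big).$$

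**Kinetic objects.** Put $W=1/(\beta\omega)$. A *mode* is a pair $\xi=(k,\sigma)$ with $\sigma=\pm1$. Write $-\xi=(-k,-\sigma)$ and $\varepsilon(\xi)=\sigma\omega(k)$. For a mode $\xi$ and a triple $\xi_1,\xi_2,\xi_3$, set
$$\mathsf e=\varepsilon_1+\varepsilon_2+\varepsilon_3,\qquad\Omega=\mathsf e-\varepsilon(\xi),\qquad\mathbf W=W_1W_2W_3,$$
$$\Theta(\xi;\xi_1,\xi_2,\xi_3)=\begin{cases}\tfrac13\mathbf 1(\sigma=\sigma_1+\sigma_2+\sigma_3)&\text{for (S)},\\(16\,\omega\omega_1\omega_2\omega_3)^{-1/2}&\text{for (C)}.\end{cases}$$
The function $\Theta$ is symmetric in $(-\xi,\xi_1,\xi_2,\xi_3)$ and is unchanged when all modes are negated.

Let $\int^c_{[k]}$ denote summation over $\sigma_1,\sigma_2,\sigma_3$ and integration $dk_1dk_2$ over $k_1+k_2+k_3=k$. Define
$$\Sigma(\xi)=6\beta\sigma\int^c_{[k]}\frac{\Theta^2\,\mathbf W\,\mathsf e}{0+i\Omega},\qquad\Gamma(k)=\Sigma(k,+),$$
$$\mathcal Lf(k)=\frac{12\pi}{W(k)}\int^c_{[k]}\Theta^2\,\mathbf W\,\delta(\Omega)\Big(f(k)-\sum_{j=1}^3\sigma_jf(\sigma_jk_j)\Big),\qquad\xi=(k,+).$$
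This $\mathcal L$ is the linearized Peierls–Boltzmann operator; compare [1, §3]. We show in §2 that it is bounded, self-adjoint and nonnegative on $L^2(W^2dk)$, whose inner product we denote by $\langle\cdot,\cdot\rangle_W$.

**Theorem.** *Fix $\theta>0$ and $\tau_0<\infty$. Let $\lambda\to0$ with $L\ge\lambda^{-2-\theta}$, and put $t=\tau/\lambda^2$. For both models the following hold uniformly in $0\le\tau\le\tau_0$, with $W,\Gamma,\mathcal L$ computed at mass $\mu$.*

*(i) Uniformly in $k\in\Lambda^*$,*
$$e^{it\omega_{\mu_\lambda}(k)}\,\mathbb E\big[\overline{\hat\psi(k,0)}\,\hat\psi(k,t)\big]-W(k)e^{-\tau\Gamma(k)}\to0 .$$

*(ii) If $f_0,f$ are continuous, $p\in\Lambda^*$ and $p/\lambda^2\to q\in\mathbb R^d$, then*
$$\mathbb E\big[\overline{\mathcal N_p(f_0)(0)}\;\mathcal N_p(f)(t)\big]\to\big\langle f_0,\,e^{-\tau(iq\cdot\nabla\omega_\mu+\mathcal L)}f\big\rangle_W .$$

There is no upper bound on $L$, so the thermodynamic limit may be taken first.

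The total energy current of the crystal is
$$J=-\tfrac12\sum_x\dot Q_x(Q_{x+e_1}-Q_{x-e_1})=\sum_k\sin k^1\,|\hat\psi(k)|^2.$$
Part (ii) with $p=0$ therefore gives the following.

**Corollary.** *For (C) and every $\tau\ge0$,*
$$L^{-d}\,\mathbb E\big[J(0)J(\tau/\lambda^2)\big]\to\langle\sin k^1,e^{-\tau\mathcal L}\sin k^1\rangle_W.$$

### Previous results

- Lukkarinen and Spohn [2] proved a tested form of (i) for (S), for $d\ge4$ and small $\tau$. They allow a class of dispersion relations and assume a clustering bound, proved in [3] for zero boundary conditions. They leave $d=3$ open and remark that the time restriction appears artificial.
- Madsen, Nam, Spohn and Tran [4] proved the fermionic analogue in 2026, again for $d\ge4$ and short times. They note that long times need new ingredients.
- The limit in the Corollary was predicted by formal arguments in [1, 5]. I know of no earlier proof of it, or of (ii), at any $\tau>0$ for either model.
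- Deng and Hani [6] derived the nonlinear wave kinetic equation for long times. Their setting is the continuum NLS with Gaussian data, in a box whose size is tied to $\lambda$. The hard-sphere analogue of (ii) is proved in [7].

The new results are (ii), the Corollary, (i) for the crystal, and (i) for (S) at all times and in $d=3$. The Theorem concerns equilibrium correlations with nearest-neighbour coupling. It does not assert that the conductivity is finite at fixed $\lambda$.

### Method

Grande and Hani [8] expand a damped-driven NLS in trees around a linear flow whose damping is of the same order as the collision rate. They then show that the resulting Lorentzians, whose widths depend on momentum, produce the kinetic kernel.

Our systems have no damping. We use similar damped trees as *test functions*, with the self-consistent damping $\lambda^2\Sigma$. The damping makes high generations small. To truncate the expansion, we prove a smoothing estimate for the true dynamics that loses only logarithms (Proposition 7). This estimate is the main new step.

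Borrowed ideas include the Wick hierarchy of [9], the use of stationarity for $L^2$ bounds [2, 7], self-energy renormalization [10], and resolvent hierarchies graded by degree [11]. Proposition 7 is in the spirit of Kato smoothing.

**Conventions.** Put $\ell=\log(1/\lambda)$ and $N=\lfloor\ell^{1/4}\rfloor$, and take $\lambda$ small. The notation $X\prec Y$ means $X\le e^{C\sqrt\ell}Y$. Thus $\ell^{CN}\prec1$, and any positive power of $\lambda$ absorbs such losses. The constants $c,C>0$ may change from line to line.

From now on $\omega,W,\Sigma,\mathcal L$ are computed at mass $\mu_\lambda=\mu+O(\lambda)$. All estimates are uniform for masses in $[\mu,2\mu]$.

## 2. Dispersion

Let $U_t(x)=\int e^{ikx-it\omega(k)}dk$.

**Lemma 1.** *For some $\delta_0\in(0,1)$, we have $\|U_t\|_{\ell^3}^3\le\|U_t\|_{\ell^4}^2\le C\langle t\rangle^{-1-\delta_0}$.*

*Proof.* The first inequality follows from $\|U_t\|_2=1$. For (S), $U_t$ factorizes over the coordinates. In one dimension,
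$$\|U_t\|_4^4=\int J_0(4t\cos(k/2))^2dk\le C\langle t\rangle^{-1}\log(2+|t|),$$
which suffices for $d\ge3$.

For (C), write
$$\|U_t\|_4^4=\int e^{-it(\omega_1-\omega_2+\omega_3-\omega_4)}dk_1dk_2dk_3,\qquad k_4=k_1-k_2+k_3.$$
Put $h=|t|^{-1/2+\epsilon}$. Integration by parts removes the region where the gradient of the phase exceeds $h$, up to $O(|t|^{-3})$. The rest has measure at most $C\sum_B\nu(B)^3$. Here $B$ runs over a grid of cubes of side $h$, and $\nu(B)=|\{\nabla\omega\in B\}|$. It suffices to bound this sum by $Ch^{4+c}$ and take $\epsilon$ small.

Let $M$ be the Hessian of $\omega$ in the first three variables. With $\mathsf c_j=\cos k^j$ and $\mathsf s_j=\sin k^j$,
$$\omega M=\operatorname{diag}(\mathsf c)-\mathsf s\mathsf s^T/\omega^2.$$
Suppose that at each point of a set $Z$ some $j\times j$ minor of $M$ has modulus at least $\gamma$. The area formula in the corresponding $j$ variables gives $|Z\cap\{\nabla\omega\in B\}|\le Ch^j/\gamma$. Indeed, the number of nondegenerate preimages is bounded, by Bézout's theorem in the variables $\mathsf c,\mathsf s,\omega$. Hence the part $\nu_Z$ of $\nu$ coming from $Z$ satisfies
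$$\sum_B\nu_Z(B)^3\le C|Z|(h^j/\gamma)^2.\tag{1}$$

Let $r=\max_{j\le3}|\mathsf c_j|$. We claim that some $2\times2$ minor has modulus at least $cr$. The principal minors of $\omega M$ are
$$\mathsf c_i\mathsf c_j-(\mathsf c_i\mathsf s_j^2+\mathsf c_j\mathsf s_i^2)/\omega^2=-(\mathsf c_i+\mathsf c_j)/\omega^2+O(r^2),$$
which proves the claim for small $r$. This minor is nonzero if $\mathsf c_i=0\ne\mathsf c_j$. If no $\mathsf c_j$ vanishes, then $M$ is a rank-one perturbation of an invertible matrix. So $M$ has rank at least two whenever $r>0$, and compactness gives the claim.

Next, $\omega^5\det M$ is a trigonometric polynomial of bounded degree whose value at $0$ is the mass. By the Remez inequality, $|\{|\det M|\le h^{1/2}\}|\le Ch^{3a}$ for some $a>0$.

Now apply (1) to three kinds of sets:

- Each shell $r\sim2^{-i}\le h^a$ gives $C2^{-i}h^4$.
- The set $\{r>h^a,\ |\det M|\le h^{1/2}\}$ gives $Ch^{4+a}$.
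- The remaining set gives $Ch^5$.

The triangle inequality in $\ell^3$ finishes the proof. ∎

For $j$-tuples of lattice modes, let $\int_{[K]}$ denote $L^{-(j-1)d}$ times the sum over all signs and all momenta with total $K$. We call this set of tuples a *fibre*. Its mass is $2^j$. Norms on $\Lambda^*$ use normalized counting measure.

**Lemma 2.** *There is $g\ge1$ on $\Lambda^*$ with $\|g\|_{2+\delta_0}\le C$ such that, for $y\in\mathbb R$, $s\ge\lambda^2$ and $b\ge0$,*
$$\int_{[K]}\mathbf 1(|\varepsilon_1+\varepsilon_2-y|\le s)\le Cg(K)s,\qquad\int_{[K]}\frac1{\lambda^2+|\varepsilon_1+\varepsilon_2-y|}\le C\ell g(K),\tag{2}$$
$$\int_{[K]}\frac{b(k_3)}{\lambda^2+|\mathsf e-y|}\le C\ell\|b\|_2 .\tag{3}$$
*The integrals are over pairs in (2) and over triples in (3).*

*Proof.* The functions $P_\pm(t,K)=\int e^{-it(\omega(k)\pm\omega(K-k))}dk$ satisfy $|P_\pm|\le1$ and $\|P_\pm(t)\|_2=\|U_t\|_4^2$. By interpolation,
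$$g_0=1+\sum_\pm\int|P_\pm|\,dt\in L^{2+\delta_0}(\mathbb T^d).$$
By Fourier inversion, $g_0(K)$ bounds the density of the continuum pair energy.

Let $g(K)$ be the average of $g_0$ over the lattice cell of $K$. Moving momenta within cells changes energies by $O(1/L)\le s$, which gives the first bound. The second follows by dyadic summation. For (3), apply (2) at fixed $\xi_3$ and use Cauchy–Schwarz. ∎

For a smooth amplitude $b$ on a fibre of triples, let $\|b\|_{\mathbb A}$ be the $\ell^1$ norm of its Fourier coefficients. A character only translates the propagators, so Hölder's inequality in position space gives
$$\Big|\int^c_{[K]}b\,e^{-it\mathsf e}\Big|\le C\|b\|_{\mathbb A}\|U_t\|_3^3\le C\|b\|_{\mathbb A}\langle t\rangle^{-1-\delta_0}.\tag{4}$$
Therefore
$$\Phi_b(K,y)=\int^c_{[K]}\frac b{0+i(\mathsf e-y)}:=\int_0^\infty\!\!\int^c_{[K]}b\,e^{-it(\mathsf e-y)}dt$$
is bounded. It is Hölder continuous in $y$, $K$ and the mass, since the derivatives of the inner integral are $O(\langle t\rangle)$. Thus $\Sigma$, and $\mathcal Lf$ for smooth $f$, are Hölder continuous in $k$ and the mass.

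Here $\pi\delta(\Omega)=\operatorname{Re}(0+i\Omega)^{-1}$. It is a limit of Lorentzians, hence a positive measure, and its mass is bounded uniformly in $k$. Put $\xi_4=-\xi$ and $[f]=\sum_{j=1}^4\sigma_jf(\sigma_jk_j)$. Symmetrization gives
$$\langle f_0,\mathcal Lf\rangle_W=\frac{3\pi}2\sum_\sigma\int dk\int^c_{[k]}\Theta^2\,W\mathbf W\,\delta(\Omega)\,\overline{[f_0]}\,[f].$$
The four marginals of this measure have bounded densities. This proves the stated properties of $\mathcal L$.

Let $\tilde\Sigma$ be defined like $\Sigma$, with $\varepsilon(\xi)$ replacing $\mathsf e$ in the numerator. Since $\Omega/(0+i\Omega)=-i$,
$$\operatorname{Re}\Sigma=\operatorname{Re}\tilde\Sigma\ge0.\tag{5}$$

The next lemma resembles the kernel asymptotics of [8, §4].

**Lemma 3.** *Let $w=w_0+\Sigma(\xi_1)+\Sigma(\xi_2)+\Sigma(\xi_3)$, where $\operatorname{Re}w_0\ge\frac12$ and $|w_0|\le\ell$. Uniformly in $K,y,w_0$ and in $b$ in a bounded subset of $C^\infty$,*
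$$\int_{[K]}\frac b{\lambda^2w+i(\mathsf e-y)}=\Phi_b(K,y)+O(\lambda^c).$$

*Proof.* The denominator has modulus at least $(\lambda^2+|\mathsf e-y|)/(C\ell)$. By (3) and its continuum version, changing it by $O(\lambda^{2+c})$ changes the integral by $O(\ell^C\lambda^c)$. Since $1/L\le\lambda^{2+\theta}$ and $w$ is Hölder, we may replace the sum by $\int^c_{[K]}$.

Take a partition of unity into $O(r^{-2d})$ bumps of width $r=\lambda^{\delta_0/(2d)}$, each with bounded $\mathbb A$-norm. By the same perturbation bound we may freeze $w$ on each bump. For constant $w$, (4) bounds the error on one bump by
$$C\int_0^\infty|e^{-\lambda^2wt}-1|\langle t\rangle^{-1-\delta_0}dt\le C(\ell\lambda^2)^{\delta_0}.$$
The sum over the bumps is $O(\ell\lambda^{\delta_0})$. ∎

## 3. The Gibbs measure and the hierarchy

Put $a_{(k,+)}=L^{d/2}\hat\psi(k)$ and $a_{-\xi}=\overline{a_\xi}$. The joint cumulant of $a_{\xi_1},\dots,a_{\xi_n}$ has the form $L^d\mathbf 1(\sum k_j=0)\kappa_n$, and vanishes for odd $n$. For (S), write $Q=\psi$, viewed as an $\mathbb R^2$-valued field.

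**Lemma 4.** *We have $\kappa_2=W\mathbf 1(\sigma_1=-\sigma_2)+O(\lambda)$, and $|\kappa_n|\prec\lambda$ for $4\le n\le10N$. The function $\mathbb E|\hat Q(k)|^2$ is even and uniformly Lipschitz.*

*Proof.* Let $\beta'=2\beta$ for (S) and $\beta'=\beta$ for (C). For $\|h\|_\infty\le1$ and $|s|\le1$, start the auxiliary diffusion
$$dQ=\big[-(\mu-\Delta)Q-\lambda|Q|^2Q+sh\big]dt+\sqrt{2/\beta'}\,dB$$
from the Gibbs law. By uniform convexity, its mean converges to the mean of the Gibbs law tilted by $e^{\beta's\,h\cdot Q}$.

Put $w_j=\partial_s^jQ/j!$. For $j\ge1$,
$$\dot w_j=-(\mu-\Delta)w_j-\lambda Mw_j+F_j,\qquad w_j(0)=0,$$
where $M$ is a nonnegative on-site matrix. Here $F_1=h$. For $j\ge2$, $F_j=-\lambda\sum(w_{j_1}\cdot w_{j_2})w_{j_3}$, summed over $j_1+j_2+j_3=j$ with all indices below $j$. Kato's inequality gives, pointwise,
$$|w_j(t)|\le\int_0^te^{-(t-t')(\mu-\Delta)}|F_j(t')|\,dt'.$$
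In particular $|w_1|\le(\mu-\Delta)^{-1}|h|\le1/\mu$. Together with uniform log-concavity at $s=0$, this gives $\|w_0(x)\|_{L^\ell}\le C\sqrt\ell$.

At most one index in each term of $F_j$ is zero. Hölder's inequality and induction therefore give
$$\sup_{t,x,s}\|w_j\|_{L^{\ell/(j-1)}}\le C\lambda j^2\sqrt\ell\le1\qquad(2\le j\le\ell).$$
By Arzelà–Ascoli in $s$, these bounds pass to the derivatives of the tilted mean. At $s=0$ its $j$-th derivative is $\beta'^j$ times the cumulant of $Q_x$ with $j$ copies of $h\cdot Q$. Polarize in $h$ and choose plane waves, at a cost $C^j$. For (C), $\dot Q$ is an independent Gaussian white noise. This proves the bound for $n\ge4$.

Treating $\lambda Mw_1$ as a source gives $\lim_t\mathbb Ew_1=(\mu-\Delta)^{-1}h+O(\lambda)$, and hence the formula for $\kappa_2$. Taking $h$ supported at one site bounds the covariance by $C(\mu-\Delta)^{-1}(x,y)$, which gives the Lipschitz bound. Evenness follows from reflection symmetry. ∎

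Define Wick polynomials for the Gibbs measure by ${:}e^{s\cdot a}{:}=e^{s\cdot a}/\mathbb Ee^{s\cdot a}$. Multiplying two generating functions gives
$${:}a^J{:}\;{:}a^M{:}=\sum_{J'\subset J,\;M'\subset M}\mathbb E\big[{:}a^{J\setminus J'}{:}\;{:}a^{M'}{:}\big]\;{:}a^{J'}a^{M\setminus M'}{:}\,.\tag{6}$$
Moreover, $\mathbb E[{:}a^J{:}\;{:}a^M{:}]$ is the sum of products of cumulants over the partitions whose blocks all meet both $J$ and $M$. By the choice of $\mu_\lambda$, both equations of motion read
$$\dot a_\xi=-i\varepsilon(\xi)a_\xi-i\lambda\sigma\int_{[k]}\Theta\;{:}a_{\xi_1}a_{\xi_2}a_{\xi_3}{:}\,.\tag{7}$$

Fix $p\in\Lambda^*$. A function at *level* $n$ is a function of $n$ modes with total momentum $p$. We use only $1\le n\le5N$. Define
$$\|\phi\|^2=n!\int_{[p]}|\phi|^2\prod_jW_j,\qquad I(\phi)=L^{-d/2}\int_{[p]}\phi\;{:}a_{\xi_1}\cdots a_{\xi_n}{:}\,.$$
Inner products are antilinear in the first slot. Symmetrization $\mathsf S$ is an orthogonal projection. For symmetric $\phi',\phi$ at levels $n',n$,
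$$\big|\mathbb E\,\overline{I(\phi')}I(\phi)-\mathbf 1_{n=n'}\langle\phi',\phi\rangle\big|\prec\lambda\|\phi'\|\|\phi\|.\tag{8}$$
Indeed, the pairings with $\kappa_2$ replaced by its leading term give the inner product. There are $\prec1$ other terms, and each contains a factor $\prec\lambda$. To bound one, fix the momentum carried by each block and apply Cauchy–Schwarz.

A *$j\to j'$ vertex with amplitude $b$* replaces $j$ specified modes $\boldsymbol\xi$ by $j'$ modes $\boldsymbol\xi'$ with the same total momentum $K$:
$$(B\phi)(\boldsymbol\xi',\boldsymbol\eta)=\int_{[K]}b(\boldsymbol\xi',\boldsymbol\xi)\,\phi(\boldsymbol\xi,\boldsymbol\eta).$$

**Lemma 5.** *We have $\frac d{dt}I(\phi)=I\big(-i\sum_j\varepsilon_j\,\phi+\lambda V\phi\big)$, where $V=V_++V_0+V_-+V_{\rm rem}$ and:*

- *$V_+=\mathsf S\sum_aA_a$, where $A_a$ is the $1\to3$ vertex on mode $a$ with amplitude $-i\sigma\Theta(\xi;\boldsymbol\xi')$.*
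- *$V_0$ is the symmetrized sum, over ordered pairs, of $2\to2$ vertices with amplitude*
$$-3i\sigma_1\sum_{\zeta=(-k_2,\pm)}\Theta(\xi_1;\xi_1',\xi_2',\zeta)\,\kappa_2(\zeta,\xi_2).\tag{9}$$
- *$V_-=\mathsf S\sum_TC_T$, summed over unordered triples, where $C_T$ is the $3\to1$ vertex with amplitude $v=-6i\beta\,\Theta(\xi';\boldsymbol\xi)\mathbf W\mathsf e$.*
- *$V_{\rm rem}$ is a symmetrized sum of $\prec1$ vertices with $j\ge3$, $j'\in\{1,2\}$ and amplitudes $\prec\lambda$.*

*Also, $-V_+^*$ has the form of $V_-$, with amplitude $\tilde v=-6i\beta\,\Theta\mathbf W\varepsilon(\xi')$.*

*Proof.* We have $\frac d{dt}{:}a^M{:}=\sum_{j\in M}\dot a_j\,{:}a^{M\setminus j}{:}$. Insert (7) and apply (6).

The terms with $J'=\emptyset$ that remove a given subset $P\subset M$ add up to $\mathbb E[\frac d{dt}{:}a^P{:}]\;{:}a^{M\setminus P}{:}$. This vanishes by stationarity. What remains of the linear term is $-i\sum\varepsilon_j$.

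In the cubic term, $|J'|=3$ gives $V_+$, and $|J'|=2$ with $|M'|=1$ gives $V_0$. For $|J'|=1$ and $|M'|=2$ there are three choices of $J'$ and two pairings. Their leading part is $-6i\sigma_1\Theta W_2W_3=-6i\beta\Theta\mathbf W\varepsilon_1$. Summing over the differentiated member of the triple gives $v$. Every other term contains a factor $\prec\lambda$, by Lemma 4.

The formula for $V_+^*$ follows from the definition of the norm and the identity $n(n+1)(n+2)=6\binom{n+2}3$. ∎

We treat the two parts of the Theorem together, with the following choices.

- **Case (i).** Set $n_0=1$, $E=\omega(p)$ and $\phi_0=\mathbf 1(\sigma=+)$. Then $I(\phi_0)=\hat\psi(p)$.
- **Case (ii).** Set $n_0=2$, $E=0$ and $\phi_0=\phi[f]$, with $f$ smooth and $|p|\le C\lambda^2$. Here $\phi[f]$ equals $f(k)/2$ at $((k+p,+),(-k,-))$ and at its transpose, and vanishes for equal signs. Then $I(\phi[f])=\mathcal N_p(f)$.

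In both cases $V_-\phi_0=V_{\rm rem}\phi_0=0$ and
$$\|V_0\phi_0\|\le C\lambda^2.\tag{10}$$
Only case (ii) needs proof. For $\sigma_1=-\sigma_2$, the amplitude (9) is
$$-i\sigma_1\mathbf 1(\sigma_1'=-\sigma_2')\,\mathbb E|\hat Q(k_2)|^2\ \text{ for (S)},\qquad-\tfrac{3i}4\sigma_1\Big(\frac{\omega_2}{\omega_1\omega_1'\omega_2'}\Big)^{1/2}\mathbb E|\hat Q(k_2)|^2\ \text{ for (C)}.$$
Since $k_1+k_2=p$, Lemma 4 shows that the two orderings of the pair cancel up to $O(|p|)$.

## 4. A smoothing estimate for the true dynamics

At each level put
$$\mathcal E=\sum_j\varepsilon_j-E,\qquad\rho=\lambda^2+|\mathcal E|,\qquad\|\phi\|_*=\lambda^{-1}\|\rho^{1/2}\phi\|\ge\|\phi\|.$$
Note that $\|\phi_0\|_*\le C$.

Let $G=\max_{a<b}g(k_a+k_b)$ at levels $n\ge3$, and $G=1$ at levels $n\le2$. Fix $\alpha\in(\frac2{2+\delta_0},1)$ and set $\chi=\mathbf 1(G\le\lambda^{-\alpha})$. By Lemma 2, the set $\{g>\lambda^{-\alpha}\}$ has measure at most $\lambda^{2+c}$.

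**Lemma 6.** *For all $\phi$,*
$$\|\rho^{-1/2}A_a\phi\|\le\ell^C\|\phi\|,\qquad\|(G/\rho)^{1/2}A_a\phi\|\le\ell^C\|G^{1/2}\phi\|,\tag{11}$$
$$\|C_T\phi\|\le\ell^C\lambda\|\phi\|_*,\qquad\|V_{\rm rem}\phi\|\prec\lambda^2\|\phi\|_*,\qquad\|V\phi\|\le\ell^C\|\phi\|.\tag{12}$$
*If $\phi=\chi\phi$, then*
$$\|(1-\chi)V_+\phi\|\le\lambda^{1+c}\|\phi\|.\tag{13}$$
*If in addition the level is at least three, then*
$$\|(1-\chi)V_0\phi\|\le\lambda^{1+c}\|\phi\|,\qquad\|\rho^{-1/2}V_0\phi\|\le\lambda^c\|\phi\|_*.\tag{14}$$

*Proof.* Let $B$ be one of our vertices and let $w,w'\ge0$ be weights. Cauchy–Schwarz on the incoming fibre gives
$$\|w'^{1/2}Bw^{1/2}\phi\|^2\le C^jn^2\sup|b|^2\,\sup_{K,\boldsymbol\eta}\Big(\int_{[K]}w'\int_{[K]}w\Big)\|\phi\|^2.\tag{15}$$
By (3), $\int_{[K]}\rho^{-1}\le C^j\ell$ on any fibre of $j\ge3$ modes. This gives (12) and the first bound in (11).

After a splitting, $G$ is at most its old value plus $O(n)$ terms $g(K'\pm k')$. Here $k'$ is a new momentum and $K'$ is constant on the fibre. So (3) also gives the second bound in (11).

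For (13) and the first bound in (14), consider the total momentum of any outgoing pair. Either it equals that of an incoming pair, where $g\le\lambda^{-\alpha}$, or it is uniformly distributed on the outgoing fibre. Hence $\int_{[K]}(1-\chi)\le Cn\lambda^{2+c}$.

For the last bound take $w=\chi/\rho$ and $w'=1/\rho$. By (2),
$$\|\rho^{-1/2}V_0\phi\|\le\ell^C\lambda^{-\alpha}\|\rho^{1/2}\phi\|=\ell^C\lambda^{1-\alpha}\|\phi\|_*.\qquad∎$$

Fix $z\ge1$. In what follows, the exponents in $\ell^C$ do not depend on $z$ or $f$. Let $F=I(\phi')$, where $\phi'$ is symmetric, at level $n_0$, with $\|\phi'\|\le C$. Define
$$u(\phi)=\lambda^2\int_0^\infty e^{-\lambda^2zt+iEt}\;\mathbb E\big[\overline{F(0)}\,I(\phi)(t)\big]dt.$$
By stationarity and (8), $u(\phi)=\langle u_n,\phi\rangle$ at level $n$, with $u_n$ symmetric and $\|u_n\|\le C$. Lemma 5 and integration by parts in $t$ give
$$u\big((\lambda^2z+i\mathcal E-\lambda V)\phi\big)=\lambda^2\,\mathbb E\,\overline FI(\phi).\tag{16}$$
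In particular $\|\mathcal Eu_n\|\le\ell^C\lambda$ for $n\le5N-2$. With $\Pi=\mathbf 1(\rho\le\lambda^{1/2})$, it follows that
$$\|(1-\Pi)u_n\|\le\ell^C\lambda^{1/2}.\tag{17}$$
Put $Y_n=\|\chi u_n\|_*$. At level $n$, Cauchy–Schwarz gives
$$\lambda^{-1}|u(\phi)|\le Y_n\|\rho^{-1/2}\phi\|+C\lambda^{-1}\|(1-\chi)\phi\|.\tag{18}$$

**Proposition 7.** *For $3\le n\le3N$ we have $Y_n\le\ell^C$.*

*Proof.* For $3\le n\le5N-2$, test (16) with $\phi=\chi\operatorname{sgn}(\mathcal E)u_n$. Then $\|\phi\|\le C$, $\|\phi\|_*\le Y_n$ and $u(\mathcal E\phi)\ge\lambda^2(Y_n^2-C)$. Therefore
$$Y_n^2\le C+\lambda^{-1}|u(V\phi)|.$$
Estimate $V_+$ and $V_0$ by (18), (11), (13) and (14). Estimate $V_-$ and $V_{\rm rem}$ by (12). This yields
$$Y_n^2\le C+\ell^CY_{n+2}+\lambda^cY_n^2+\ell^CY_n,$$
and hence
$$1+Y_n\le\ell^C(1+Y_{n+2})^{1/2}.$$
Trivially $1+Y_n\le\lambda^{-2}$ at every level. For $n\le3N$, iterating $N$ times gives $1+Y_n\le\ell^{2C}\exp(2\ell\,2^{-N})$. The exponential tends to $1$. ∎

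## 5. Damped trees

Put $\boldsymbol\Sigma=\sum_j\Sigma(\xi_j)$, and define $\tilde{\boldsymbol\Sigma}$ in the same way. Set
$$D=\lambda^2(z+\boldsymbol\Sigma)+i\mathcal E,\qquad\phi_m=\lambda D^{-1}V_+\phi_{m-1}\quad(1\le m\le N).$$
By (5) and $|\boldsymbol\Sigma|\le CN$, we have $|D|\ge\rho/\ell$.

A *history* $\mathcal T$ specifies, at each of $m$ steps, which mode splits and what its sign is. There are $\prec1$ histories. Given a history, the final configuration determines the configuration after each step $j$. We mark quantities evaluated there by a superscript $(j)$. Then
$$\phi_m=\mathsf S\sum_{\mathcal T}\phi_{\mathcal T},\qquad\phi_{\mathcal T}=\phi_0^{(0)}\prod_{j=1}^m\frac{\lambda b_j}{D^{(j)}},$$
where $b_j=-i\sigma\Theta$ is the amplitude of step $j$.

By (11), each step maps $\|\cdot\|$ to $\|\cdot\|_*$ with norm at most $\ell^C$, with or without the weight $G^{1/2}$. Consequently
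$$\|(G^{(j)})^{1/2}\phi_{\mathcal T}\|_*\prec1\quad(j\le m),\qquad\|(\rho^{(j)})^{1/2}\phi_{\mathcal T}\|_*\prec\lambda\quad(j<m).\tag{19}$$

**Proposition 8.** *For $2\le m\le N$,*
$$\|\Pi(\lambda^{-1}V_-\phi_m+\boldsymbol\Sigma\phi_{m-1})\|+\|\Pi(\lambda^{-1}V_+^*\phi_m-\tilde{\boldsymbol\Sigma}\phi_{m-1})\|\le\lambda^c.$$
*Up to $O(\lambda^c)$ in norm, $\lambda^{-1}\Pi V_-\phi_1$ equals $-\Gamma(p)\phi_0$ in case (i) and $-\phi[\mathcal Lf]$ in case (ii).*

*Proof.* We treat $V_-$. Replacing $v$ by $\tilde v$ treats $-V_+^*$.

Let $m\ge2$. Since $V_-\phi_m=\mathsf S\sum_{\mathcal T,T}C_T\phi_{\mathcal T}$, it suffices to analyse each term up to an error $\prec\lambda^c$. Write $T=\{\xi_1,\xi_2,\xi_3\}$, and let $\xi'$ be the merged mode, with momentum $K$.

Let $r\ge1$ be the last step that creates a member of $T$, and let $T_r$ be the triple created at that step. A mode that is neither in $T$ nor an ancestor of a member of $T$ is constant on the fibre integrated by $C_T$. Cases (a), (b) and (c) below are exhaustive.

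**(a) Immediate recombination: $T=T_m$.** Suppose first that $\xi'$ and the parent of $T_m$ have opposite signs. Then $\rho^{(m-1)}\ge c$ on the support of $\Pi$, because $\omega\ge c$. This part is $\prec\lambda$, by (12) and (19).

Otherwise $\xi'$ is the parent. On the support of $\Pi$ we have $\mathcal E^{(m)}=\mathsf e-y$ with $y=\varepsilon(\xi')+O(\lambda^{1/2})$. Lemma 3 gives
$$\int_{[K]}\frac{v\,b_m}{D^{(m)}}=-\Sigma(\xi')+O(\lambda^c).$$
Summing over histories produces $-\Pi\boldsymbol\Sigma\phi_{m-1}$.

**(b) Crossings: $r\ge2$ and $T\ne T_r$.** Let
$$Z=\{\rho^{(r-1)}\le\lambda,\ \ G^{(r-1)}\le\lambda^{-1/4},\ \ G^{(r)}\le\lambda^{-1/4}\}.$$
By (12) and (19), the complement of $Z$ contributes $\prec\lambda^{1/8}$. By (15), it remains to prove that
$$\int_{[K]}\mathbf 1_Z/\rho^{(m)}\le\lambda^c\tag{20}$$
on each fibre that meets $Z$. On the fibre, $\mathcal E^{(m)}=\mathsf e+\text{const}$.

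Suppose $T_r=\{\xi_1,\xi_2,\zeta\}$, with parent $\xi_*$. Then $\mathcal E^{(r-1)}=\varepsilon(\xi_*)+\varepsilon_3+\text{const}$. The pair $(\xi_*,\xi_3)$ has fixed total momentum, at which $g\le\lambda^{-1/4}$. By (2), $Z$ confines $k_3$ to a set of measure $C\lambda^{3/4}$. Now (3) gives (20).

Suppose instead that $T_r=\{\xi_3,\zeta,\zeta'\}$, with parent $\xi_*$. Then $\mathcal E^{(r-1)}=\varepsilon_1+\varepsilon_2+\varepsilon(\xi_*)+\text{const}$. Applying (2) at fixed $\xi_3$ shows that $Z$ has measure at most $C\lambda$ in the fibre. So the region $\rho^{(m)}\ge\lambda^{1/2}$ contributes at most $C\lambda^{1/2}$ to (20). On the rest of $Z$, subtracting the two energies gives
$$|\varepsilon(\xi_*)+\varepsilon(-\xi_3)-\text{const}|\le2\lambda^{1/2}.$$
The pair $(\xi_*,-\xi_3)$ has the same total momentum as $(\zeta,\zeta')$, at which $g\le\lambda^{-1/4}$. Hence $k_3$ lies in a set of measure $C\lambda^{1/4}$, and (3) again gives (20).

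**(c) Delayed recombination: $r<m$, and $T=T_r$ or $r=1$.** Here we need a cancellation. Put
$$X=\lambda^2\big(z/2+\Sigma(\xi_1)+\Sigma(\xi_2)+\Sigma(\xi_3)\big)+i\mathsf e.$$
For $j\ge r$ we have $D^{(j)}=D_j'+X$, where $D_j'$ is constant on the fibre and $\operatorname{Re}D_j'\ge\lambda^2/2$.

The function $R(X)=\prod_{j=r}^m(D_j'+X)^{-1}$ is analytic in the right half-plane and has at least two factors. Cauchy's formula gives
$$R(X)=\frac1{2\pi}\int_{\mathbb R}\frac{R(iy)}{X-iy}\,dy,\qquad\int_{\mathbb R}R(iy)\,dy=0.$$

The other factors that vary on the fibre form a smooth amplitude $b$. It is $vb_r$ if $r\ge2$, and $vb_1\phi_0^{(0)}$ if $r=1$. Put $S(y)=\int_{[K]}b/(X-iy)$. For any $y_0$ that is constant on the fibre,
$$\int_{[K]}bR(X)=\frac1{2\pi}\int_{\mathbb R}R(iy)\big(S(y)-S(y_0)\big)dy.$$
Choose $y_0=\mathsf e-\mathcal E^{(r)}$ and write $y=y_0+s$. By Lemma 3 and Hölder continuity, for some $c<\frac12$,
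$$|S(y)-S(y_0)|\le C\big(\lambda^c+\min(1,|s|^c)\big).$$

Put $\Delta_j=\mathcal E^{(j)}-\mathcal E^{(r)}$. Since $|D_j'+iy|\ge(\lambda^2+|s+\Delta_j|)/\ell$, we obtain
$$\lambda^{-1}|C_T\phi_{\mathcal T}|\prec\Psi\int_{\mathbb R}a(s)\prod_{j=r+1}^m\frac\lambda{\lambda^2+|s+\Delta_j|}\,ds,\qquad a(s)=\frac{\lambda^c+\min(1,|s|^c)}{\lambda^2+|s|}.$$
Here $\Psi=1$ if $r=1$. Otherwise $\Psi$ is the modulus of the tree stopped after step $r-1$. In either case $\|\Psi\|\prec1$.

Uniformly in $\Delta_m$, we have $\int\langle s\rangle^{-1/2}(\lambda^2+|s+\Delta_m|)^{-1}ds\le C\ell$. By Cauchy–Schwarz, the square of the $s$-integral above is therefore at most
$$C\ell\lambda^2\int\frac{\langle s\rangle^{1/2}a(s)^2}{\lambda^2+|s+\Delta_m|}\prod_{j=r+1}^{m-1}\frac1{\lambda^2+|s+\Delta_j|}\,ds.$$
Integrate over the fibres created at steps $m,m-1,\dots,r+1$, in this order. Each costs $C\ell$, by (3). Then integrate $\Psi^2$ over the remaining variables. The result is
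$$\|\lambda^{-1}C_T\phi_{\mathcal T}\|^2\prec\lambda^2\int\langle s\rangle^{1/2}a(s)^2ds\le C\lambda^{2c}.$$
This completes the proof for $m\ge2$.

**The first generation.** In case (i), $\Pi$ selects the sign $+$ and the computation in (a) applies.

In case (ii), $\Pi$ selects pairs with opposite signs. Pointwise at level four,
$$V_+\phi_0=\tfrac i4\,\Theta\,[f]+O(\lambda^2).$$
The error is harmless by (3). There are four triples $T$. By Lemma 3, up to $O(\lambda^c)$, the function $\lambda^{-1}V_-\phi_1$ on such pairs is the symmetrization of
$$6\beta\int^c_{[k']}\frac{\Theta^2\,\mathbf W\,\mathsf e\,[f]}{0+i\Omega}.$$
Up to another $O(\lambda^c)$, symmetrization averages the values at $\xi'$ and $-\xi'$. Negating all modes preserves $\mathsf e[f]$ and reverses $\Omega$. The average therefore replaces $(0+i\Omega)^{-1}$ by $\pi\delta(\Omega)$. For $\sigma'=+$ we have $\beta\mathsf e=1/W(k')$ on $\Omega=0$, so the result is $-\frac12\mathcal Lf(k')$. ∎

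**Proposition 9.** *We have $\|\phi_N\|\le\ell^{C-cz}$, with $c,C$ independent of $z$ and $f$.*

*Proof.* Put $\gamma_m=\langle\phi_m,\operatorname{Re}\boldsymbol\Sigma\,\phi_m\rangle$. Then $0\le\gamma_m\le C_0m\|\phi_m\|^2$ for $m\ge1$, where $C_0=1+4\sup|\Sigma|$.

Pair the identity $D\phi_m=\lambda V_+\phi_{m-1}$ with $\phi_m$. For $m\ge2$,
$$z\|\phi_m\|^2+\gamma_m=\lambda^{-1}\operatorname{Re}\langle V_+^*\phi_m,\phi_{m-1}\rangle=\gamma_{m-1}+O(\lambda^c).\tag{21}$$
The last equality uses Proposition 8 and (5). The complement of $\Pi$ is negligible, because $\|(1-\Pi)\phi_{m-1}\|\prec\lambda^{3/4}$ and $\|\lambda^{-1}V_+^*\phi_m\|\prec1$.

Thus $(1+z/(C_0m))\gamma_m\le\gamma_{m-1}+O(\lambda^c)$. Since $\gamma_1\le\ell^C$ by (11),
$$\gamma_{N-1}\le C_z\ell^CN^{-z/C_0}+O(N\lambda^c).$$
Apply (21) with $m=N$ and recall that $N=\lfloor\ell^{1/4}\rfloor$. ∎

## 6. Proof of the Theorem

**Step 1: testing the hierarchy.** Define cut-off trees by $\varphi_0=\phi_0$ and $\varphi_m=\lambda\chi D^{-1}V_+\varphi_{m-1}$. Then
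$$\phi_m-\varphi_m=(1-\chi)\phi_m+\lambda\chi D^{-1}V_+(\phi_{m-1}-\varphi_{m-1}).$$
By (11) and (19),
$$\|\phi_m-\varphi_m\|_*\prec\lambda^{\alpha/2}.\tag{22}$$
The definition of $\varphi_m$ gives the exact identity
$$\begin{aligned}\lambda^{-2}(\lambda^2z+i\mathcal E-\lambda V)\sum_{m=0}^N\varphi_m={}&(z+i\lambda^{-2}\mathcal E)\phi_0-\lambda^{-1}V_-\varphi_1\\&-\sum_{m=2}^N\big(\boldsymbol\Sigma\varphi_{m-1}+\lambda^{-1}V_-\varphi_m\big)\\&-\lambda^{-1}\sum_{m<N}(1-\chi)V_+\varphi_m-\lambda^{-1}\sum_{m\le N}(V_0+V_{\rm rem})\varphi_m\\&-(\boldsymbol\Sigma+\lambda^{-1}V_+)\varphi_N.\end{aligned}$$
Apply $u$. By (16) and (8), the left side becomes $\langle\phi',\phi_0\rangle+O(\lambda^c)$. On the right side:

- The second line gives $O(\lambda^c)$, by (22), (12), (17) and Proposition 8.
- The third line gives $O(\lambda^c)$. Use (13) for $V_+$, (12) for $V_{\rm rem}$, and (10) for $V_0\varphi_0$. For $V_0\varphi_m$ with $m\ge1$, use (18), (14) and Proposition 7.
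- The last line gives at most $\ell^C\|\varphi_N\|$, by (18), (11), (13) and Proposition 7. By (22) and Proposition 9, this tends to zero for $z\ge z_0$, where $z_0$ does not depend on $f$.

The first line is evaluated by Proposition 8, again using (22), (12) and (17). For every fixed $z\ge z_0$ we conclude that
$$(z+\Gamma(p))\,u(\phi_0)=\langle\phi',\phi_0\rangle+o(1)\quad\text{in case (i)},\tag{23}$$
$$u\big(\phi[(z+\mathcal A)f]\big)=\langle\phi',\phi[f]\rangle+o(1)\quad\text{in case (ii)},\tag{24}$$
where $\mathcal A=iq\cdot\nabla\omega+\mathcal L$. By the continuity proved in §2, we may now evaluate $\Gamma$ and $\mathcal A$ at mass $\mu$.

**Step 2: Laplace transforms.** In case (i), compactness reduces uniformity in $k$ to the study of sequences $p\to k$. With $\phi'=\phi_0$, (23) gives
$$u(\phi_0)\to\frac{W(k)}{z+\Gamma(k)}.$$

In case (ii), take $\phi'=\phi[f_0]$. For continuous $f_1$, convergence of Riemann sums gives $\limsup|u(\phi[f_1])|\le C\|f_1\|_W$. The operator $\mathcal A$ is bounded and $\operatorname{Re}\mathcal A\ge0$, so $z+\mathcal A$ is invertible. In (24), choose smooth $f$ approximating $(z+\mathcal A)^{-1}f_0$ in $L^2$. It follows that
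$$u(\phi[f_0])\to\langle f_0,(z+\mathcal A)^{-1}f_0\rangle_W.$$

**Step 3: all kinetic times.** Put
$$\mathcal C_\lambda(\tau)=e^{iE\tau/\lambda^2}\,\mathbb E\big[\overline{F(0)}F(\tau/\lambda^2)\big].$$
Let $\mathcal C(\tau)$ be $W(k)e^{-\tau\Gamma(k)}$ in case (i), and $\langle f_0,e^{-\tau\mathcal A}f_0\rangle_W$ in case (ii).

By stationarity and Bochner's theorem, $\mathcal C_\lambda(\tau)=\int e^{i\tau x}d\nu_\lambda(x)$ for a positive measure $\nu_\lambda$. By (8), its mass tends to $\mathcal C(0)$. By Step 2, every vague limit $\nu$ satisfies
$$\int\frac{d\nu(x)}{z-ix}=\int_0^\infty e^{-z\tau}\mathcal C(\tau)\,d\tau\qquad(z\ge z_0).$$
Uniqueness of Laplace transforms gives $\int e^{i\tau x}d\nu=\mathcal C(\tau)$ for all $\tau\ge0$. This determines $\nu$ and shows that no mass is lost. Hence $\nu_\lambda\to\nu$ weakly, and $\mathcal C_\lambda\to\mathcal C$ uniformly on $[0,\tau_0]$.

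This proves (i), and (ii) for $f=f_0$. Polarization gives (ii) in general. ∎
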